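\documentclass[11pt,a4paper]{article}
\usepackage[margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Herm}{\mathrm{Herm}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\sk}{\mathsf k}
\newcommand{\sw}{\mathsf w}
\newcommand{\vs}{\varsigma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
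\newtheorem{lemma}{Lemma}
\renewcommand{\thesubsection}{\arabic{section}\Alph{subsection}}

\begin{document}
\title{The $N$-channel white-noise Schr\"odinger operator and random band matrices:
Lyapunov spectrum and universality of the Painlev\'e~I edge in all three Dyson classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Fyodorov's formula expressing the density of states and the total
Lyapunov growth of the $N$-channel white-noise Schr\"odinger operator through an
outgoing Kontsevich integral. We strengthen it to a formula for every individual
Lyapunov exponent, valid for $\beta=1,2,4$ and arbitrary channel thresholds.
We then prove that the large-$N$ spectral edge is described by a tritronqu\'ee
solution of Painlev\'e~I, including the case of odd $N$ for $\beta=1$.

Finally we prove the conjecture of Fyodorov and Le Doussal ($\beta=2$) and of
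Fyodorov ($\beta=1,4$) that the same profiles describe the edge of $M\times M$
random band matrices of bandwidth $1\ll W\ll M^{5/6}$. This holds for symmetric
sub-Gaussian entries and a general class of band profiles. It identifies Sodin's
edge functions and gives the sharp constant in their tails.
\end{abstract}

\section{Introduction and summary}

Halperin~\cite{Halperin} expressed the density of states of the scalar
white-noise Schr\"odinger operator through Airy functions. For $N$ coupled
channels the corresponding formula is recent. Fyodorov and Le
Doussal~\cite{FLD} found it in the unitary class. Fyodorov~\cite{F} treated all
three Dyson classes by finding the stationary law of the Riccati matrix at
complex energy and factorizing its normalization. Three steps of~\cite{F} are
argued at the physics level: the uniqueness of that law, the factorization, and
the large-$N$ edge limit. The last is not carried out for $\beta=1$ and odd $N$.
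Only the sum of the Lyapunov exponents is obtained there. Grabsch~\cite{Grabsch}
has since derived the individual exponents for $\beta=2$, assuming stationarity
of a modified Riccati process, and left $\beta=1,4$ open.

Refs.~\cite{FLD,F} also conjecture that the edge profiles are those of random
band matrices. For random signs and random phases, Sodin~\cite{Sodin} proved
that the edge counting function has a limit $\sigma_\beta$. He found its leading
behaviour inside the band and an upper bound outside it. Liu and
Zou~\cite{LZ1,LZ2} extended the theory to other profiles and entries. These works
describe the limit by a sum over diagrams, and the conjecture has been checked
on the first few of them. Here we prove it, together with the results on the
operator from which it arose.

\subsection{Outline of the main results}

Let $\F=\R,\C,\mathbb H$ for $\beta=1,2,4$. Let $\Herm$ be the space of $N\times N$
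Hermitian matrices over $\F$, with inner product $\Tr XX'$ and the associated
volume. For $\beta=4$ we use $2N\times2N$ complex matrices, $\Tr$ is half the
trace, and Kramers pairs are counted once. Let $B$ be Brownian motion in $\Herm$
with generator $T\Delta$, and fix a threshold matrix $K\in\Herm$. We study
\[
\mathcal H=-\partial_x^2+K+B'(x).
\]
For $K=0$ this is the operator of~\cite{F}. We write $\nu(E)$ for its integrated
density of states per unit length, defined with Dirichlet conditions, and put
$\rho=\nu'$. The $N$ largest Lyapunov exponents are
$\gamma_1\ge\dots\ge\gamma_N$. Throughout,
\[
(\theta,\vs)=(1,-1),\ (1,0),\ (2,1)\quad\text{for }\beta=1,2,4,\qquad n=\theta N .
\]

\paragraph*{1. The Kontsevich integral (Sec.~\ref{s:law}).}
For $\cE\in\Herm+i\Herm$ consider the Riccati equation
\be\label{ric}
dZ=-(\cE+Z^2)\,dx+dB\quad\text{on}\quad \cS=\{Z=A-iP:\ A,P\in\Herm,\ P>0\}.
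\ee
The curve $\mathsf c(u)=e^{i\pi/6}\big(u-i\sqrt{(1+u^2)/3}\,\big)-i$, $u\in\R$, runs
from $e^{-2\pi i/3}\infty$ to $+\infty$ and has $\im\mathsf c<-1$. Functional
calculus gives a surface $\mathfrak C=\mathsf c(\Herm)\subset\cS$. Put
\[
\cJ(\cE)=\int_{\mathfrak C}e^{-\Tr(\cE Z+Z^3/3)/T}\,dZ,\qquad
\Xi(z)=-T\,\partial_z\log\cJ(z-K).
\]

\begin{theorem}\label{t:law}
(i) If $\im\cE$ is positive definite, then \eqref{ric} has a unique stationary
law, which attracts every initial condition. Moreover $\cJ(\cE)\ne0$, and for
every bounded holomorphic $\varphi$ on $\cS$,
\be\label{holo}
\av{\varphi(Z)}=\cJ(\cE)^{-1}\int_{\mathfrak C}\varphi(Z)\,e^{-\Tr(\cE Z+Z^3/3)/T}\,dZ .
\ee
(ii) If $\cE=E+i\eta-K$ with $\eta>0$, then $A$ and $Y=\eta P^{-1}$ have the
stationary density $e^\Phi/|\cJ(\cE)|^2$, where
\[
-T\Phi=\Tr\big[Y(A-\tfrac12Y)^2+(E-K)Y+\tfrac1{12}Y^3+\eta^2Y^{-1}\big].
\]
(iii) $\cJ(z-K)\neq0$ for $\im z\ge0$, and
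$\Xi(E)=\gamma_1+\dots+\gamma_N-i\pi\nu(E)$ for every real $E$.
\end{theorem}

Parts (ii) and (iii) are the main formulas of~\cite{F}. Part (i) also allows
channel-dependent absorption.

\paragraph*{2. All Lyapunov exponents (Sec.~\ref{s:lyap}).}
Let $U$ be a Haar-distributed isometry $\F^k\to\F^N$. Put $\cY_0=1$ and
\be\label{Yk}
\cY_k(E)=\int_{\R_+^k}\prod_{i<j}\frac{|y_i-y_j|^\beta}{(y_i+y_j)^{\beta/2}}
\prod_i y_i^{\frac{\beta(N-k)-1}2}e^{-\frac{Ey_i+y_i^3/12}T}\,
\big\langle e^{\Tr(KU\mathrm{diag}(y)U^\dagger)/T}\big\rangle_U\,dy .
\ee

\begin{theorem}\label{t:lyap}
For $\beta=1,2,4$, every $K$, every real $E$ and $1\le k\le N$,
\[
\gamma_k(E)=\frac T2\,\partial_E\log\frac{\cY_{k-1}(E)}{\cY_k(E)} .
\]
The inverse localization length is $\gamma_N=T\rho/(2\nu)$.
\end{theorem}

For $\beta=2$ and $K=0$ these are Grabsch's formulas~\cite{Grabsch}.

\paragraph*{3. The large-$N$ edge (Secs.~\ref{s:ode} and \ref{s:edge}).}
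Powers of $-t$ are taken with $\arg(-t)=\arg t-\pi$. The equation $y''=6y^2+t$ has
a tritronqu\'ee solution with
\be\label{yas}
y(t)=\sqrt{-t/6}+O(t^{-2})
\ee
at infinity in closed subsectors of $-\pi/5<\arg t<7\pi/5$~\cite{JK,Kapaev}. It
has no poles in this sector or at the origin~\cite{CHT}. Put
$\sk(t)=\frac{\sqrt3}2(-t/6)^{1/4}$. By the Liouville--Green
theorem~\cite[Ch.~6]{Olver}, the equation $q''=\frac34yq$ has a solution
$q_1\sim\sk^{-1/2}e^{-\int\sk}$ in $-\pi/5<\arg t<3\pi/5$ and a solution
$q_4\sim\sk^{-1/2}e^{\int\sk}$ in $3\pi/5<\arg t<7\pi/5$. On any ray of its sector,
each is the only decaying solution up to a factor. In particular $q_1$ decays at
$+\infty$ and $q_4$ at $-\infty$. Define
\[
v_1=q_1'/q_1,\quad v_2=0,\quad v_4=q_4'/q_4,\qquad
\Upsilon_\beta=y-2v_\beta',\qquad \varrho_\beta=-\im\Upsilon_\beta .
\]
The scaling $\Xi(z;T)=\lambda\,\Xi(z/\lambda^2;T/\lambda^3)$, valid for $K=0$, lets
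us fix the value of $NT$.

\begin{theorem}\label{t:edge}
The function $\Upsilon_\beta$ has no poles in $\im t\ge0$. Let $K=0$, $\beta NT=4$
and $b=(4/n)^{2/5}$. As $N\to\infty$ through all integers, locally uniformly in
$t\in\R$,
\[
\rho\big(-3+\tfrac12b^2t\big)=\frac{Nb}{2\pi}\,\big(\varrho_\beta(t)+o(1)\big).
\]
\end{theorem}

For $\beta=2$ the double scaling limit of the cubic matrix model was established
by Bleher and Dea\~no~\cite{BD} with Riemann--Hilbert methods. Our proof is
different and covers the three classes together.

\paragraph*{4. Random band matrices (Secs.~\ref{s:maps} and \ref{s:band}).}
Let $H_{uv}=S(u-v)^{1/2}h_{uv}$, $u,v\in\mathbb Z/M$, be Hermitian over $\F$. We make
two assumptions, with fixed constants $c_0>0$ and $C_0\ge1$.
\begin{itemize}
\item $S$ is an even probability distribution on $\mathbb Z$ with
$c_0\mathbf 1_{0<|x|\le c_0W}\le WS(x)\le c_0^{-1}\mathbf 1_{|x|\le W}$. Its variance is
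denoted by $\sw^2$.
\item The $h_{uv}$ are independent up to Hermiticity and symmetric in law, with
$\av{|h_{uv}|^2}=1$ and $\av{|h_{uv}|^{2j}}\le C_0^{j-1}(2j-1)!!$. For $u\ne v$ their
$\beta$ real components are uncorrelated and have equal variances.
\end{itemize}

\begin{theorem}\label{t:band}
Let $\fa=54^{-1/5}(\theta\sw)^{-4/5}$. If $W\to\infty$ and $W/M^{5/6}\to0$, then for
every $t\in\R$
\[
\frac1{M\fa^{3/2}}\,\big\langle\#\{\text{eigenvalues of $H$ above }2-\fa t\}\big\rangle
\longrightarrow\frac{\sqrt6}\pi\int_{-\infty}^t\varrho_\beta(t')\,dt' .
\]
\end{theorem}

In Sodin's models $S$ is uniform on $0<|x|\le W$, so $\sw^2\sim W^2/3$. The function
$\sigma_\beta(\xi)$ is the limit of $W^{6/5}/M$ times the mean number of eigenvalues
above $2-\xi W^{-4/5}$. Therefore
\be\label{sigma}
\sigma_\beta(\xi)=\frac{6^{1/5}}{\pi\theta^{6/5}}\int_{-\infty}^{6^{1/5}\theta^{4/5}\xi}\varrho_\beta(t)\,dt .
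\ee
This is the conjecture of~\cite{FLD} and~\cite[App.~C]{F}, with the constants
proposed there. Appendix~\ref{s:tail} deduces the tail predicted in those papers:
\be\label{tail}
-\log\sigma_\beta(\xi)\sim\tfrac{4\sqrt3}5\,\beta\,|\xi|^{5/4},\qquad\xi\to-\infty .
\ee

\subsection{The mechanisms behind the proofs, and layout}

Equation~\eqref{ric} is a complex Langevin equation for the cubic matrix model.
Section~\ref{s:law} uses the interpolation argument known for such
equations~\cite{ASS}. It is rigorous here because the flow contracts $\cS$.
Section~\ref{s:lyap} normalizes $k$ solutions by their Gram matrix, as in the
double commutation method~\cite{GT}. This gives a Langevin dynamics with an
explicit Gibbs state.

Section~\ref{s:ode} turns the five-diagonal Pfaffians of~\cite{F} into exact
differential equations in the energy. In Sec.~\ref{s:edge}, positivity of the
density of states makes their solutions a normal family and selects the limit.

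Section~\ref{s:maps} uses the same equations to evaluate a sum of
one-dimensional Feynman integrals in each genus. Section~\ref{s:band} finds these
integrals in the moments of band matrices, following the diagram method
of~\cite{Sodin,LZ1,LZ2}, and sums the series by a Fourier transform.

We write $\C^+$ for the upper half-plane. A \emph{Herglotz} function is a
holomorphic $f$ on $\C^+$ with $\im f\ge0$. Its integral representation gives
\be\label{herg}
|f'(z)|\le\im f(z)/\im z,\qquad |f''(z)|\le2\im f(z)/(\im z)^2 .
\ee
We use Echeverr\'ia's theorem~\cite[Thm.~4.9.17]{EK} in the following form. For a
non-explosive diffusion with smooth coefficients, a probability density that
solves the stationary Fokker--Planck equation is invariant.

\section{The stationary law and its normalization}\label{s:law}

\subsection{Loss of memory}

The equation $\Psi''=(B'-\cE)\Psi$ is a linear system with continuous
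coefficients for $(\Psi,\Psi'-B\Psi)$, and
$(\im\Psi^\dagger\Psi')'=-\Psi^\dagger(\im\cE)\Psi$. Suppose the initial data have
full rank and $\im\Psi^\dagger\Psi'\le0$. Then this matrix is negative definite at
all later times, so $Z=\Psi'\Psi^{-1}$ exists and has $P>0$.

Hence, for $x<x'$, the flow $\phi_{x,x'}$ of \eqref{ric} is a holomorphic self-map
of $\cS$. It maps the closure of $\cS$ in the Grassmannian continuously into
$\cS$. This closure is compact and contains the Dirichlet data $\Psi=0$,
$\Psi'=I$. The domain $\cS$ is biholomorphic to a bounded one. By the
Earle--Hamilton theorem~\cite{EH}, a holomorphic self-map with relatively compact
image is a strict contraction for the Carath\'eodory--Reiffen distance.

The contraction ratios of the maps $\phi_{j,j+1}$ are independent and identically
distributed, so the diameter of $\phi_{0,L}(\cS)$ tends to zero almost surely. The
sets $\phi_{x-L,x}(\cS)$ are nested and their diameters have the same laws. They
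therefore shrink to a point $Z(x)$. This is an ergodic stationary solution, and
its law is the unique stationary law and attracts every initial condition.

\subsection{Holomorphic statistics}

Let $I(\varphi)$ be the integral in \eqref{holo} and put
$u_x(Z)=\av{\varphi(\phi_{0,x}(Z))}$. The function $u_x$ is bounded and holomorphic.
By Cauchy's estimates its $Z$-derivatives are jointly continuous in $(x,Z)$, and
they are bounded on $\mathfrak C$, where $P>1$. It\^o's formula and the Markov
property give $\partial_xu=T\Delta u-\Tr[(\cE+Z^2)\nabla u]$, with holomorphic
derivatives. Thus
\[
e^{-\Tr(\cE Z+Z^3/3)/T}\,\partial_xu=T\operatorname{div}\big(e^{-\Tr(\cE Z+Z^3/3)/T}\nabla u\big).
\]
The weight is $O(e^{-c\|Z\|^3})$ on $\mathfrak C$, so $I(u_x)$ is constant by Stokes'
theorem. As $x\to\infty$, $u_x\to\av\varphi$ pointwise and boundedly. Hence
$I(\varphi)=\av\varphi\,\cJ(\cE)$. In particular, for $Q\ge0$,
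\be\label{char}
\cJ(\cE+iTQ)=\av{e^{-i\Tr QZ}}\,\cJ(\cE).
\ee
If $\cJ(\cE)$ vanished, the entire function $\cJ$ would vanish identically. We now
exclude this. For scalar $z$, diagonalization gives
\be\label{eig}
\cJ(z)=\mathrm{const}\int_{\lambda_1\prec\dots\prec\lambda_N}\prod_{i<j}(\lambda_j-\lambda_i)^\beta
\prod_je^{-(z\lambda_j+\lambda_j^3/3)/T}d\lambda_j ,
\ee
where $\prec$ is the order along $\mathsf c$. Move the contour onto the rays
$e^{-2\pi i/3}\R_+$ and $\R_+$, and let $z=-\kappa^2\to-\infty$. Configurations with
all eigenvalues on $\R_+$ give the real integral over positive matrices. Each
eigenvalue on the other ray loses a factor $e^{2\kappa^3/3T}$, up to powers of
$\kappa$. With $\mathsf d=\dim\Herm$, Laplace's method gives
\be\label{lap}
\cJ(-\kappa^2)\sim(\pi T/\kappa)^{\mathsf d/2}e^{2N\kappa^3/3T}.
\ee
This proves Theorem~\ref{t:law}(i).

\subsection{Factorization}

For $\cE=E+i\eta-K$, Eq.~\eqref{ric} reads
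\[
dA=(K-E-A^2+\eta^2Y^{-2})\,dx+dB,\qquad dY=(AY+YA-Y^2)\,dx .
\]
As observed in~\cite{F}, the two drifts equal $T(\nabla_A+\nabla_Y)\Phi$ and
$-T\nabla_A\Phi$. So $e^\Phi$ solves the stationary Fokker--Planck equation.
Integrating out $A$, which is Gaussian with mean $Y/2$, and the eigenvectors of
$Y$ leaves a constant times
\be\label{marg}
(\text{integrand of }\cY_N)\times e^{-\eta^2\sum_iy_i^{-1}/T}.
\ee
Thus $\mathcal Z=\int e^\Phi$ is finite, even at $\eta=0$. The stationary law is
therefore $e^\Phi/\mathcal Z$, and $Z$ has all moments when $\eta>0$.

Differentiating \eqref{char} at $Q=0$ gives $\av Z=-T\nabla\log\cJ$. It follows that
$\log\mathcal Z$ and $\log|\cJ|^2$ have the same gradient in $E-K$, namely
$-\av Y/T=-2\av A/T$. They also have the same $\eta$-derivative,
$-2\av{\Tr P}/T$. So $\mathcal Z=c|\cJ|^2$ with a constant $c$. By monotone convergence
this persists at $\eta=0$, and hence $\cJ(E-K)\ne0$. For $K=0$, $\eta=0$ and
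$E=-\kappa^2$, Laplace's method at $Y=2\kappa$ gives
$\mathcal Z\sim(\pi T/\kappa)^{\mathsf d}e^{4N\kappa^3/3T}$. Comparison with \eqref{lap}
gives $c=1$, which proves (ii).

We record one consequence for $K=0$. The function $T\Phi$ does not depend on
$T$. It has compact superlevel sets and a unique, non-degenerate maximum, at
$Z=\sqrt{-z}$. So, as $T\to0$,
\be\label{weak}
Z-\sqrt{-z}=O(T^{1/2}),\qquad Y=O(1)\qquad\text{in every }L^p,
\ee
locally uniformly in $z\in\C^+$. By scaling, $\Xi(z)=\av{\Tr Z}\sim N\sqrt{-z}$ as
$z\to\infty$ in closed subsectors of $\C^+$, for fixed $N$ and $T$.

\subsection{The density of states}

Let $Z^D=\Psi'\Psi^{-1}$ start from Dirichlet data at $x=0$, with $\cE=z-K$. The
trace maps $\cS$ holomorphically into the lower half-plane, so the hyperbolic
distance between $\Tr Z^D(x)$ and $\Tr Z(x)$ tends to zero. Their difference is
thus $o(\Tr P(x))$. By the theorems of Birkhoff and Vitali, almost surely
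\[
L^{-1}\textstyle\int_1^L\Tr Z^D\,dx\to\av{\Tr Z}=\Xi(z)\quad\text{locally uniformly in }\C^+ .
\]
The function $\det\Psi(L;z)$ is entire of order at most $\frac12$, and its zeros are
the Dirichlet eigenvalues $E_j(L)$. Hadamard's theorem gives
\[
-\partial_z\int_1^L\Tr Z^D\,dx=\sum_j\frac1{E_j(L)-z}-\sum_j\frac1{E_j(1)-z}.
\]
Hence \emph{$-\Xi'$ is Herglotz}. Integrate this identity from a real point below
both spectra, where $Z^D$ is Hermitian. We obtain
$L^{-1}\sum_j|\arg(E_j(L)-z)|\to-\im\Xi(z)$. The left side is $\pi$ times the Poisson
integral of $\nu_L(E)=L^{-1}\#\{j:E_j(L)\le E\}$. So $\nu_L\,dE$ converges vaguely to
$-\pi^{-1}\im\Xi(E)\,dE$. Each $\nu_L$ is monotone and the limit is continuous, so
$\nu_L(E)\to-\pi^{-1}\im\Xi(E)$ for every $E$. This is the imaginary part of (iii).
The real part is obtained in the next section.

\section{Real energy: the whole Lyapunov spectrum}\label{s:lyap}

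\subsection{A Langevin dynamics for $k$ solutions}

Let $Q,\Pi$ be $N\times k$ matrices over $\F$ and put $Y=QQ^\dagger$. Consider
\be\label{lang}
dQ=\Pi\,dx,\qquad
d\Pi=dB\,Q-\big(\Pi Q^\dagger+Q\Pi^\dagger+E-K+\tfrac14Y^2\big)Q\,dx ,
\ee
and set $\mathsf H=\Tr\Pi^\dagger\Pi+\Tr[(E-K)Y+\frac1{12}Y^3]$. The map
$\sigma:X\mapsto XQ$ on $\Herm$ has the adjoint
$\sigma^*\Pi=\frac12(\Pi Q^\dagger+Q\Pi^\dagger)$. So \eqref{lang} is the Hamiltonian flow
of $\mathsf H/2$, together with the noise $\sigma\,dB$ and the friction
$-2\sigma\sigma^*\Pi$. Both parts preserve the density $e^{-\mathsf H/T}$. The generator
applied to $\mathsf H$ is at most $C\Tr Y\le C'(\mathsf H+C')$, so there is no
explosion. Hence $e^{-\mathsf H/T}dQ\,d\Pi$ is invariant.

Since $d\Pi$ is a Hermitian matrix times $Q$, the matrix
$\mathsf M=Q^\dagger\Pi-\Pi^\dagger Q$ is conserved. We may therefore restrict the
invariant measure to $\|\mathsf M\|<\varepsilon$, normalize it, and let
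$\varepsilon\to0$. Let $y_i$ be the eigenvalues of $Q^\dagger Q$. Given $Q$, the matrix
$\mathsf M$ is a centred Gaussian. Its density is largest at $0$, where it is
proportional to $\prod_{i<j}(y_i+y_j)^{-\beta/2}\prod_iy_i^{-(\beta-1)/2}$. The radial
part of $dQ$ is $\prod_{i<j}|y_i-y_j|^\beta\prod_iy_i^{\beta(N-k+1)/2-1}dy$. By dominated
convergence the measures have a weak limit, which is invariant because
solutions depend continuously on their initial data. This limit has a density
on the manifold $\{\mathsf M=0,\ \operatorname{rank}Q=k\}$. Under it the $y_i$ are
distributed according to the integrand of \eqref{Yk}.

\subsection{Volume growth}

Start \eqref{lang} from this law, independently of $B$. Solve
$C'=\frac12Q^\dagger Q\,C$ with $C(0)=I$, and put $\Psi=QC$. Then
$\Psi'=(\Pi+\frac12YQ)C$. The constraint $\mathsf M=0$ gives $Y\Pi+\Pi Q^\dagger Q=Y'Q$, and so
\[
\Psi''=\big(\Pi'+Y'Q+\tfrac14Y^2Q\big)C=(B'+K-E)\Psi .
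\]
The logarithm of the $k$-volume of the frame $(\Psi;\Psi')$ equals
$\frac12\int_0^x\Tr Y$ plus a finite stationary process.

We claim that this volume grows at the rate $\gamma_1+\dots+\gamma_k$. The transfer
matrix preserves the Wronskian form. It therefore has a Cartan decomposition
$O_1\,\mathrm{diag}(e^{a},e^{-a})\,O_2$, with $O_1,O_2$ in a connected compact group that
acts transitively on isotropic $k$-planes. Here $a_1\ge\dots\ge a_N\ge0$ and
$a_j/x\to\gamma_j$. The volume in a plane $V$ is multiplied by a factor between
$e^{a_1+\dots+a_k}D(O_2V)$ and $e^{a_1+\dots+a_k}$, where $D$ is the volume factor of the
projection onto the first $k$ coordinates. The function $D^2$ is real analytic
and not identically zero. If $V$ is a uniformly distributed isotropic plane, the
law of $D(O_2V)$ does not depend on $x$ and has no atom at $0$. So
$x^{-1}\log D(O_2V)\to0$ in probability. The same then holds for every absolutely
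continuous law of $V$. Our initial plane has such a law, because
$(Q;\Pi+\frac12YQ)$ runs through all isotropic frames with $Q$ of full rank. This
proves the claim.

By the ergodic theorem, $\frac1{2x}\int_0^x\Tr Y$ converges in $L^1$, and we have just
identified its limit. Taking means,
\[
\gamma_1+\dots+\gamma_k=\tfrac12\av{\Tr Y}=-\tfrac T2\,\partial_E\log\cY_k .
\]
For $k=N$ we have $\cY_N\propto|\cJ(E-K)|^2$, so the sum equals $\re\Xi(E)$. This
completes the proof of Theorem~\ref{t:law}.

Finally we argue as in~\cite[Sec.~6]{F}. We have
$\pi\nu=\lim_{\eta\to0}\eta\av{\Tr Y^{-1}}$ under the law \eqref{marg}. The measure
$\eta y^{-3/2}e^{-\eta^2/Ty}dy$ tends to $\sqrt{\pi T}\,\delta_0$. Dominated convergence,
with $|y_i-y_j|\le y_i+y_j$, gives $\nu=N\sqrt{T/\pi}\;\cY_{N-1}/\cY_N$. Hence
$\gamma_N=T\rho/(2\nu)$, and Theorem~\ref{t:lyap} is proved. \qed

\section{Exact finite-$N$ equations in the energy}\label{s:ode}

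From now on $K=0$, $\beta NT=4$ and $N\ge2$. Put $\epsilon=2/n$, so that $\epsilon=T/2$
for $\beta=1$ and $\epsilon=T$ otherwise. A dot denotes $-\epsilon\,\partial_z$. Let
$\Sigma_m$ be the function $\Xi$ of the unitary problem with $m$ channels at
temperature $\epsilon$. The functions
\[
r=\dot\Sigma_n,\qquad R=\theta\,\dot\Xi
\]
are Herglotz, and $\rho=N\im R/(2\pi)$ on the real axis.

\begin{proposition}\label{p:ode}
For $\im z\ge0$ we have $r\ne0$ and
\be\label{A}
2r+r^{-2}+z+\frac{2r\ddot r-\dot r^2}{4r^2}=0 .
\ee
For $\beta=1,4$ and either parity of $N$, the function $G=\vs(\theta\Xi-\Sigma_n)$ satisfies
\be\label{B}
2\vs\dot G+G^2-2dG+r=0,\qquad d=\frac{2+\vs\dot r}{2r}.
\ee
\end{proposition}

\begin{proof}
Let $w=e^{-(z\lambda+\lambda^3/3)/\epsilon}$ on the curve $\mathsf c$. Its Hankel determinants
do not vanish, by \eqref{eig} and Theorem~\ref{t:law}. So there are monic orthogonal
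polynomials $\pi_m$ with norms $h_m\ne0$, and
$\lambda\pi_m=\pi_{m+1}+d_m\pi_m+r_m\pi_{m-1}$ with $r_m=h_m/h_{m-1}$. Integration by parts
and $\dot w=\lambda w$ give the usual string and Toda relations~\cite{FLD,F}:
\[
d_m^2+r_m+r_{m+1}+z=0,\quad r_m(d_m+d_{m-1})=m\epsilon,\quad
\dot h_m=d_mh_m,\quad\dot d_m=r_{m+1}-r_m .
\]
Hence $\Sigma_m=\sum_{j<m}d_j$, $\pi_m=\lambda^m-\Sigma_m\lambda^{m-1}+\cdots$ and $r=r_n$. Also
$d_n=(2+\dot r)/2r$ and $d_{n-1}=(2-\dot r)/2r$. Substitution into
$\dot d_n=-d_n^2-2r-z$ gives \eqref{A}.

For $\beta=4$ and $\beta=1$, respectively, define the skew forms
\[
[f,g]=\int(fg'-f'g)\,w,\qquad
[f,g]=\iint_{\lambda\prec\lambda'}\big(f(\lambda)g(\lambda')-g(\lambda)f(\lambda')\big)
w^{\frac12}(\lambda)\,w^{\frac12}(\lambda').
\]
Let $\tau_k=\Pf(1,\lambda,\dots,\lambda^{k-1})$ be the Pfaffian of the form on these vectors.
For $\beta=1$ and odd $k$ we put in front an extra vector $\star$, with
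$[\star,f]=\int fw^{1/2}$ and $\lambda\star=0$. By de Bruijn's formula~\cite{dB},
$\cJ\propto\tau_n$. By Theorem~\ref{t:law}, none of these Pfaffians vanishes. In all cases
$2[f,g]^{\textstyle\cdot}=[\lambda f,g]+[f,\lambda g]$. The Pfaffian is alternating and
multilinear in the vectors, so
\be\label{dpf}
2\dot\tau_k=\Pf(1,\dots,\lambda^{k-2},\lambda^k).
\ee

We use the monic bases of~\cite{F}. For $\beta=4$ let $e_k=\pi_k$, $m=k$ and $c=1/\epsilon$.
Integration by parts gives $[e_j,e_k]=c\int(z+\lambda^2)\pi_j\pi_kw$ for $j<k$. For
$\beta=1$ let $e_0=1$, $e_1=\pi_1$, and for $k\ge2$ let
\[
m=k-2,\qquad c=4\epsilon,\qquad
e_k=-2\epsilon\,w^{-1/2}(\pi_mw^{1/2})'=(z+\lambda^2)\pi_m-2\epsilon\pi_m' .
\]
Then $[f,e_k]=c\int f\pi_mw$ and $[\star,e_k]=0$, so the extra vector does not affect
what follows. In both classes $e_k=\lambda^k-\Sigma_m\lambda^{k-1}+\cdots$ for $k\ge2$, and
\[
[e_j,e_k]=0\ \ (j<k-2),\qquad[e_{k-2},e_k]=ch_m,\qquad
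[e_{k-1},e_k]=ch_m(d_{m-1}+d_m)\ \ (k\ge3).
\]
Put $g_m=ch_m\tau_{k-2}/\tau_k$. Expand \eqref{dpf}, and then $\tau_k$ itself, along the
last row. This gives
\[
2\dot\tau_k/\tau_k=\Sigma_m+g_m\ \ (k\ge2),\qquad
r_m/g_m=d_{m-2}+d_{m-1}-g_{m-2}\ \ (k\ge4).
\]
Together they give $2\dot\tau_{k-2}/\tau_{k-2}=\Sigma_m-r_m/g_m$. The logarithmic derivative
of the definition of $g_m$ now reads
\[
2\dot g_m/g_m=2d_m-r_m/g_m-g_m .
\]
Take $m=n$ and note that $\theta\Xi=2\dot\tau_n/\tau_n$. For $\beta=4$ we have $k=n$, so $G=g_n$
and \eqref{B} holds with $d=d_n$. For $\beta=1$ we have $k-2=n$, so $G=r/g_n$. Since
$\dot r/r=d_n-d_{n-1}$, Eq.~\eqref{B} holds with $d=d_{n-1}$.
\end{proof}

Introduce the edge variables
\[
\zeta=z+3=\tfrac12b^2t,\qquad r=1-b\,y^N(t),\qquad G-d=-2\vs\sqrt b\,v^N(t).
\]
Since $\epsilon=\frac12b^{5/2}$, the dot equals $-\sqrt b\,\partial_t$. Dropping the
superscript $N$, Eqs.~\eqref{A}, \eqref{B} and the relation $R=r+\vs\dot G$ become
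\be\label{scaled}
\begin{gathered}
(1-by)y''=6y^2-4by^3+t(1-by)^2-\tfrac b2y'^2,\\
v'+v^2=\tfrac34y+O(\sqrt b),\qquad R=1-b\big(y-2v'+O(\sqrt b)\big).
\end{gathered}
\ee
The error terms depend only on $b,y,y',y''$, and are uniform when these are
bounded.

\section{Large $N$: the edge and the selection of solutions}\label{s:edge}

\begin{lemma}\label{l:rigid}
(a) A solution of Painlev\'e~I that is holomorphic in $\C^+$ and satisfies
\eqref{yas} in closed subsectors of $\C^+$ equals $y$.

(b) Let $\vartheta_1=\pi/2$ and $\vartheta_4=4\pi/5$. A solution of $v'+v^2=\frac34y$ with
$v\sim\vs\sk$ on the ray $\arg t=\vartheta_\beta$ equals $v_\beta$.
\end{lemma}

\begin{proof}
(a) On the ray $t=e^{3\pi i/5}x$, the difference $f$ of the two solutions obeys
$f_{xx}=-(\sqrt{24x}+O(x^{-2}))f$. So $I=|f_x|^2+\sqrt{24x}\,|f|^2$ satisfies
$I_x\ge-Cx^{-9/4}I$. By \eqref{yas} and Cauchy's estimate, $I\to0$. Hence $I\equiv0$.

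(b) The function $\exp\int v$ solves $q''=\frac34yq$ and decays on the ray.
\end{proof}

We now prove Theorem~\ref{t:edge}. We work on the ray $\arg\zeta=\vartheta_\beta$, with
$\vartheta_2=\pi/2$, and put
\[
\eta=\im z,\qquad\delta=\epsilon/\eta,\qquad\Theta=|\zeta|^{1/2}+|\zeta| .
\]
Constants do not depend on $N$. Note that $\delta=O(\sqrt b)$ for $|t|\ge1$.

\paragraph*{1. The planar root.}
For $z\in\C^+$ the equation $2r+r^{-2}+z=0$ has no real root. So the number of its
roots in $\C^+$ is constant, and large $z$ shows that it is one. Call this root
$r_0(z)$. Then $r_0\sim(-z)^{-1/2}$ at infinity, and $r_0=1-\sqrt{-\zeta/3}+O(\zeta)$ at the
edge. For real $z<-3$ we have $r_0\in(0,1)$.

The function $\Delta_0=r_0^{-2}-r_0$ has no zero in $\C^+$, because $r_0=e^{2\pi i/3}$
corresponds to $\im z<0$. So $|\Delta_0|\asymp\Theta$ in closed subsectors. We take the
branch of $\sqrt{\Delta_0}$ that is positive for $z<-3$. It behaves as $\sqrt{-z}$ at
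infinity and as $(-3\zeta)^{1/4}=2\sqrt b\,\sk(t)$ at the edge.

\paragraph*{2. An a priori estimate.}
Let $\Omega$ be the last term of \eqref{A}. By \eqref{herg},
$|\Omega|\le2\delta^2\im r/|r|$. So $|\Omega|\le\eta/2$ far out on the ray. Wherever this
inequality holds we have
\be\label{apr}
r=r_0(z+\Omega),\qquad |\Omega|\le C\delta^2|\zeta|^{1/2}\le C|t|^{-5/2}\eta .
\ee
By continuity, \eqref{apr} holds for all $|t|\ge t_*$, where $t_*$ is a large
constant.

\paragraph*{3. Painlev\'e~I.}
By \eqref{apr}, $y^N$ is bounded at the point $|t|=t_*$ of the ray. Since $-y^N$ is
Herglotz, the family is locally bounded in $\C^+$. By \eqref{scaled}, every limit
$\tilde y$ solves Painlev\'e~I. By \eqref{herg},
$6\tilde y^2+t=\tilde y''=O(|\tilde y|/|t|^2)$ in closed subsectors. Together with
$\im\tilde y\le0$ this gives \eqref{yas}, so $\tilde y=y$ by Lemma~\ref{l:rigid}.

The first equation of \eqref{scaled} is a regular perturbation of Painlev\'e~I,
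and $y$ has no poles in $\im t\ge0$. By continuous dependence on initial data,
$y^N\to y$ with two derivatives, locally uniformly in the closed half-plane. This
proves the theorem for $\beta=2$ and shows that $\im y\le0$ on $\R$.

\paragraph*{4. Selection for $\beta=1,4$.}
Put $X=G-d$, $\Delta=d^2-r$ and $D=R-r=\vs\dot G$. Equation~\eqref{B} and its derivative
read
\be\label{XD}
X^2=\Delta-2D,\qquad \vs XD=-\dot D+\dot d\,G-\tfrac12\dot r .
\ee
Let $|t|\ge t_*$ and let $N$ be large. By \eqref{apr}, $|r|\asymp(1+|\zeta|)^{-1/2}$ and
$\im r\le C|r|^3\Theta$. Then \eqref{herg} gives
\[
\Delta=\Delta_0(z+\Omega)(1+O(\delta)),\quad|\dot d|\le C\delta|r|\Theta,\quad
|\dot r|\le C\delta\Theta,\quad|\dot D|\le\delta(|D|+C\Theta).
\]
The last bound uses that both $R$ and $r$ are Herglotz.

Wherever $|D|\le|\Delta|/4$, we have $|X|\asymp\Theta^{1/2}$ and $|G|\le C/|r|$. The second
equation of \eqref{XD} then gives
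\be\label{boot}
|D|/|\Delta|\le C\delta\,\Theta^{-1/2}\le C|t|^{-5/4}.
\ee
For fixed $N$ and $z\to\infty$ we have $G=o(|z|^{1/2})$, by the remark after
\eqref{weak}. So there $X\sim-\sqrt{-z}$ and $D=o(\Delta)$. After enlarging $t_*$, continuity
gives \eqref{boot} for all $|t|\ge t_*$. It also fixes the sign:
$X=-\sqrt\Delta\,(1+O(|t|^{-5/4}))$. Consequently $v^N$ is locally bounded on this part
of the ray, and every limit equals $\vs\sk\,(1+O(|t|^{-5/4}))$. By \eqref{scaled} and
Lemma~\ref{l:rigid}, the limit is $v_\beta$.

\paragraph*{5. The real axis.}
Write $v^N=(q^N)'/q^N$, with $q^N=1$ at the point $|t|=t_*$ of the ray. The function
$q^N$ has no zeros in $\im t\ge0$, and it solves $q''=(\frac34y+o(1))q$. So it converges
there, locally uniformly, to a multiple of $q_\beta$. By Hurwitz's theorem $q_\beta$
has no zeros in $\C^+$. On the real axis,
\be\label{wr}
(\im\bar q_\beta q_\beta')'=\tfrac34|q_\beta|^2\im y .
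\ee
So $\im\bar q_\beta q_\beta'$ is strictly monotone, and it tends to zero at one end of
$\R$. It never vanishes, and hence neither does $q_\beta$. Thus $v^N\to v_\beta$ together
with the first derivative, locally uniformly in $\im t\ge0$. The last equation of
\eqref{scaled} gives Theorem~\ref{t:edge}. \qed

\section{Genus expansion at the edge}\label{s:maps}

\subsection{Maps, cores and schemes}

A \emph{map} with $k$ edges is a gluing in pairs of the sides of a rooted $2k$-gon,
each pair being glued with or without a twist. If it has $\mathsf v$ vertices, its
(Euler) \emph{genus} is $s=k+1-\mathsf v$. This is the cycle rank of its graph. Give
it the weight $\omega=1$, $\mathbf 1_{\rm orientable}$ or $(-1)^s$ for $\beta=1,2,4$.

We use the following Wick rule. Attach to the edges independent centred
variables $h\in\F$ whose real components are uncorrelated and have variance
$1/\beta$. Write $h,\bar h$ on the two sides of an untwisted pair and $h,h$ on those
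of a twisted pair. Then
\be\label{wick}
\av{\re(\text{product around the polygon})}=\omega\,\theta^{-s}.
\ee
This is evident for $\beta=1,2$. For $\beta=4$ see~\cite{MW,BP}.

For $s\ge1$, removing leaves repeatedly gives the \emph{core} of the map. For $s=1$
there is one core of each length, a one-sided cycle, and it has $\omega=-\vs$. For
$s\ge2$, erasing the vertices of degree two gives a \emph{scheme} with $e$ edges,
where $s\le e\le3s-3$. The upper bound is attained exactly by trivalent schemes.
By double counting of roots, a sum over maps with weight $1/(2k)$ equals a sum
over schemes with weight $1/(2e)$, followed by sums over the subdivisions of the
edges and over the plane trees inserted in the corners (see~\cite{CMS}). Define
\[
f_0=\frac1{96},\qquad f_1=\frac\vs2,\qquad
f_s=\sum_{\substack{\text{trivalent schemes}\\ \text{of genus }s}}\frac\omega{2e}
\int\prod_{\text{edges }uv}e^{-|x_u-x_v|}\,dx\quad(s\ge2).
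\]
The integral is over the positions of all vertices but one. Put
\be\label{series}
\hat\Upsilon_\beta=\sum_{s\ge0}c_s(-t)^{-\alpha_s},\quad\alpha_s=\frac{5s-2}4,\quad
c_s=-\frac{16}{\sqrt6}(5s-6)\chi^sf_s,\quad\chi=\frac{54^{1/4}}{32}.
\ee

\begin{proposition}\label{p:formal}
The formal series $\hat y=\hat\Upsilon_2$ solves Painlev\'e~I. For $\beta=1,4$ we have
$\hat\Upsilon_\beta=\hat y-2\hat v'$, where $\hat v=\vs\sk+\cdots$ is a series in the powers
$(-t)^{1-\alpha_s}$, $s\ge1$, that solves $\hat v'+\hat v^2=\frac34\hat y$.
\end{proposition}

For example, $f_2=\frac19$ for $\beta=2$ and $f_2=\frac{13}9$ otherwise, which gives
$c_2=-\frac1{48}$ and $c_2=-\frac{13}{48}$. Sums of this kind express the map asymptotics
constants $t_g$ and $p_g$~\cite{CMS,CD}. Proposition~\ref{p:formal} corresponds to the
known recursions for these constants~\cite{BGR,GM,Carrell}. We derive it from
Proposition~\ref{p:ode}, which also fixes all normalizations.

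\subsection{Proof of Proposition~\ref{p:formal}}

\paragraph*{1. The perturbation series.}
Let $Z_+$ be the stationary Riccati solution coming from the right, so that
$Z_+'=z+Z_+^2-B'$. Put $\mathsf g=(Z+Z_+)^{-1}$, and note that $\|\mathsf g\|\le\|Y\|/\eta$. We
have $\mathsf g'=-1+Z\mathsf g+\mathsf gZ$, while $Z_z=\partial_zZ$ obeys $Z_z'=-1-ZZ_z-Z_zZ$.
Hence $(\Tr\mathsf gZ_z)'=-\Tr Z_z-\Tr\mathsf g$. All terms are integrable, by
Theorem~\ref{t:law}(ii) and Cauchy's formula. Stationarity gives the Johnson--Moser
identity~\cite{JM}, $-\Xi'=\av{\Tr\mathsf g}$.

With $\kappa_0=\sqrt{-z}$, the difference $\tilde Z=Z-\kappa_0$ satisfies
$\tilde Z(x)=\int_{-\infty}^xe^{-2\kappa_0(x-x')}(dB-\tilde Z^2dx')$. Iterating this equation
expands $Z$, $Z_+$ and $\mathsf g$ in homogeneous polynomials of the noise. By
\eqref{weak} these expansions are asymptotic as $T\to0$ in every $L^p$. For a small
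bounded potential, $\mathsf g$ is the diagonal of the resolvent kernel. Its
homogeneous terms are therefore those of the Born series, and this identity
passes to white noise by mollification.

Now apply Wick's theorem and \eqref{wick}, and integrate in $z$. No constants
arise, because by scaling the coefficient of $T^k$ in $\Xi$ is a multiple of
$\kappa_0^{1-3k}$. For $\beta NT=4$ we obtain
\be\label{born}
\frac\Xi N\sim\kappa_0-\sum_{\text{maps}}\frac{\omega\,n^{-s}}{2k}\,4^k
\int\prod_{\text{corners}}\cG_{\kappa_0}(x-x'),\qquad
\cG_\kappa(x)=\frac{e^{-\kappa|x|}}{2\kappa}.
\ee
Here each edge carries a position, one position is fixed, and $x,x'$ belong to
the two edges at a corner. By scaling, \eqref{born} is an asymptotic expansion as
$z\to\infty$ in sectors, so it can be differentiated.

Insert \eqref{born} into \eqref{A} and \eqref{B}, with denominators cleared. The
coefficient of each power of $\kappa_0$ is a polynomial in $1/n$ that vanishes for
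infinitely many $n$. So both equations hold order by order in $1/n$.

\paragraph*{2. Summation at fixed genus.}
Write the right side of \eqref{born} as $-\sum_{s\ge0}n^{-s}F_s$. The sums below converge
for large negative $z$, and their closed forms are analytic for $z<-3$. Summing over
trees replaces $\kappa_0$ by $\kappa$, where $\kappa^2=\kappa_0^2-4\cG_\kappa(0)$. Thus
$\kappa=1/r_0$ and $F_0'=\cG_\kappa(0)=r_0/2$. Put $\mathsf m=(1-\kappa^{-3})^{1/2}$. This is an
analytic function of $(-3\zeta)^{1/4}$ near $0$, and $\mathsf m\sim(-3\zeta)^{1/4}$.

A vertex of degree two carries the kernel $\cG_\kappa^2$, and $4\cG_\kappa^2$ has the
Fourier transform $4\kappa^{-1}/(p^2+4\kappa^2)$. Summing over cycles gives
\[
F_1=\frac\vs2\int\log\frac{p^2+4\kappa^2\mathsf m^2}{p^2+4\kappa^2}\,\frac{dp}{2\pi}
=-\vs\kappa(1-\mathsf m)=-\vs+2\mathsf mf_1+O(\mathsf m^2).
\]
For $s\ge2$, summing over subdivisions gives each edge of a scheme the kernel
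\[
4\delta(x)+4\kappa^{-2}\mathsf m^{-1}e^{-2\kappa\mathsf m|x|}.
\]
Each vertex carries a cycle of kernels $\cG_\kappa$, which decays exponentially in its
diameter. For a trivalent vertex at $\kappa=1$ its total mass is
$\int(1+p^2)^{-3}\frac{dp}{2\pi}=\frac3{16}$.

Splitting the integral according to the order of the positions shows that $F_s$ is
rational in $(\kappa,\mathsf m)$. It is therefore a convergent Laurent series in
$\mathsf m$. Rescale the positions of the vertices by $2\mathsf m$. A scheme with $e$ edges
and $\mathsf v$ vertices then contributes $O(\mathsf m^{1-e-\mathsf v})$, and terms containing
$\delta(x)$ are smaller. The trivalent schemes dominate, and
\[
F_s=\Big(\frac4{\mathsf m}\Big)^{3s-3}\Big(\frac3{16}\Big)^{2s-2}(2\mathsf m)^{3-2s}\big(f_s+O(\mathsf m)\big)
=2\mathsf m\Big(\frac9{16\mathsf m^5}\Big)^{s-1}\big(f_s+O(\mathsf m)\big).
\]

\paragraph*{3. The leading singular terms.}
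Substitute $\zeta=\frac12b^2t$ and $n^{-1}=\frac14b^{5/2}$. To leading order,
$\mathsf m=\sqrt b\,(-3t/2)^{1/4}$ and $9/(16n\mathsf m^5)=\chi(-t)^{-5/4}$. The series
\[
R=2\sum_{s\ge0}n^{-s}F_s',\qquad G=-\vs\sum_{s\ge1}n^{1-s}\big(F_s-F_s|_{\beta=2}\big)
\]
become power series in $\sqrt b$ whose coefficients are formal series in
$(-t)^{-1/4}$. By step 2,
\[
r=1-b\hat y+\cdots,\qquad R=1-b\hat\Upsilon_\beta+\cdots,\qquad G=1-2\vs\sqrt b\,\hat v+\cdots,
\]
with $\hat v$ of the stated form. The lowest order of \eqref{scaled} is the
assertion. \qed

\section{The edge of random band matrices}\label{s:band}

\subsection{High moments}

\begin{proposition}\label{p:mom}
Under the assumptions of Theorem~\ref{t:band}, if $k\fa\to p>0$ then
\be\label{L}
\frac{\av{\Tr(H/2)^{2k}}}{2M\fa^{3/2}}\longrightarrow
L(p)=-\sqrt6\sum_{s\ge0}c_s\frac{p^{\alpha_s-1}}{\Gamma(\alpha_s)} .
\ee
The series converges absolutely for every $p>0$.
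\end{proposition}

\paragraph*{1. From walks to labelled maps.}
Expand the trace over closed walks of length $2k$. By symmetry of the entries, a
walk contributes only if it crosses each bond $\{u,v\}$ an even number $2j$ of
times. Pair the steps along each bond, and glue paired sides so that their labels
match. On a diagonal bond, glue them in the direction of the walk. This gives a
map whose vertices are labelled by $\mathbb Z/M$. Its \emph{weight} is $M^{-1}$ times
the product of $S$ over its edges.

Call the labelling \emph{simple} if the edges lie on distinct off-diagonal bonds.
A walk with a simple labelling has only one pairing. By \eqref{wick} it contributes
$\omega\theta^{-s}$ times its weight to $M^{-1}\av{\Tr H^{2k}}$.

Any other walk contributes at most its weight times $C_0^J\prod(2j-1)!!$, where
$J=\sum(j-1)$ and both run over the bonds used. We claim that a uniformly random
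pairing has mean genus at least $J/3$. Glue one pair at a time. The quantity
\[
(\text{number of pairs glued})+1-(\text{number of boundary circles})
\]
starts at $0$ and ends at $s$. It increases at each step, unless the two sides lie
on the same boundary circle and point in opposite directions, in which case it
is unchanged. Orient every circle. If $2j'\ge4$ sides of a bond remain, at most
$j'^2$ of the $j'(2j'-1)$ pairs point in opposite directions. So the quantity
increases with probability at least $\frac13$, which proves the claim.

By Jensen's inequality, $C_0^J\prod(2j-1)!!\le\sum_{\rm pairings}C_0^{3s}$. Hence these walks
contribute at most the total weight of the non-simple labelled maps, each
multiplied by $C_0^{3s}$.

\paragraph*{2. A bound uniform in the genus.}
Let $\mathsf Z_s$ be the total weight of labelled maps of genus $s$ with $k$ edges, and
$\mathsf C_s(\ell)$ that of labelled cores with $\ell$ edges. The labels on the trees sum
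to one. Counting plane forests therefore gives, for $s\ge1$,
\be\label{forest}
\mathsf Z_s=\sum_{\ell\ge1}\binom{2k}{k-\ell}\mathsf C_s(\ell),\qquad
4^{-k}\binom{2k}{k-\ell}\le\frac{e^{-\ell^2/2k}}{\sqrt k}.
\ee
For $s=0$, $\mathsf Z_0$ is the Catalan number.

Our assumptions give $|\hat S(\vartheta)|\le1-c\min(1,W^2\vartheta^2)$ for $|\vartheta|\le\pi$,
and $\sum S^2\le C/W$. Apply Fourier inversion on $\mathbb Z/M$, using Parseval's identity
for the range $|\vartheta|>1/W$. This yields
\be\label{rw}
S^{*\ell}(x)\le\frac C{W\sqrt\ell}+\frac1M,\qquad
S^{*\ell}(x)=\frac{e^{-x^2/2\sw^2\ell}+o(1)}{\sw\sqrt{2\pi\ell}} .
\ee
The second formula holds uniformly for $|x|\le M/2$ when $\ell\to\infty$ and
$W\sqrt\ell=o(M)$.

Put $\Lambda=W^{2/5}$, $\tau=\ell/\Lambda$ and $\varepsilon=W^{6/5}/M\to0$. Then $k\asymp\Lambda^2$
and $\fa^{-3/2}\asymp\Lambda^3$. Take a connected graph with $e$ edges and cycle rank
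$s\ge2$, and subdivide its edges into chains of lengths $\ell_i$ with sum $\ell$. Bound
each of the $s$ chains outside a spanning tree by
$C(1+\varepsilon\sqrt\tau)/(W\sqrt{\ell_i})$, and sum over the labels along the tree. To sum
over the $\ell_i$, compare $\ell_i^{-1/2}$ with the Taylor coefficients of $(1-x)^{-1/2}$.
The total weight is at most
\be\label{graph}
\Big(\frac{C(1+\varepsilon\sqrt\tau)}W\Big)^s\,\frac{\ell^{\,e-s/2-1}}{\Gamma(e-s/2)} .
\ee

There are at most $(Cs)^s$ schemes of genus $s$. Indeed, the tour of a spanning tree
encodes a scheme by a word of length $2e$ in three letters, a pairing of $2s$
half-edges, and $s$ twists. Each scheme enters $\mathsf C_s(\ell)$ with the factor $\ell/e$,
and $s\le e\le\min(\ell,3s-3)$. With $\varpi=(5s-6)/2$, Stirling's formula gives
\be\label{core}
\Lambda^3\mathsf C_s(\ell)\le C^ss^{-3s/2}\,\tau^{\varpi}(1+\varepsilon\sqrt\tau)^s .
\ee
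This also holds for $\mathsf C_1(\ell)=S^{*\ell}(0)$. Inserting it into \eqref{forest} gives
\[
\Lambda^34^{-k}\mathsf Z_s\le C^s(s^{-s/4}+\varepsilon^s).
\]
For small $\varepsilon$ this is summable even with the factor $C_0^{3s}$. We may therefore
pass to the limit at fixed $s$, and the limiting series converges absolutely.

\paragraph*{3. The limit at fixed genus.}
Include the factor $\omega$ in the weights. By \eqref{core} we may keep $\tau$ in a
compact subset of $(0,\infty)$. By \eqref{graph}, schemes that are not trivalent are
smaller by a factor $1/\ell$. For a trivalent scheme we use \eqref{rw}. The chains of a
spanning tree converge weakly to Gaussian laws, and the other chains converge
uniformly to heat kernels. The sum over the $\ell_i$ is a Riemann sum, dominated by
$\prod\ell_i^{-1/2}$ over the chains outside the tree.

The limiting integral is a power of $\ell$. Its coefficient follows from the Laplace
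transform of the heat kernel, which is $e^{-\sqrt{2\mu}|x|}/\sqrt{2\mu}$. The limit of
$\mathsf C_s(\ell)/2\ell$ thus has the transform $\sw^{-s}f_s(2\mu)^{-\varpi}$, and so
\[
\mathsf C_s(\ell)=2\,\sw^{-s}(\ell/2)^{\varpi}\big(f_s+o(1)\big)/\Gamma(\varpi).
\]
For $s=1$ this is \eqref{rw} at $x=0$. Now use
$4^{-k}\binom{2k}{k-\ell}\sim(\pi k)^{-1/2}e^{-\ell^2/k}$ and the duplication formula:
\[
4^{-k}\theta^{-s}\mathsf Z_s=\frac{128\,k^{\alpha_s-1}\big(f_s+o(1)\big)}{(32\theta\sw)^s\,\Gamma(\alpha_s-1)} .
\]
For $s=0$ this is the Catalan asymptotics $k^{-3/2}/\sqrt\pi$. Since
$\fa^{-5/4}=32\theta\sw\chi$, division by $2\fa^{3/2}$ gives the terms of \eqref{L}.

\paragraph*{4. Non-simple labellings are negligible.}
Fix $s$. By the domination in step 3 we may discard cores having a chain of length
at most two. Suppose that two vertices of a core carry the same label.
Identifying them gives a subdivision of one of finitely many graphs with cycle
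rank $s+1$ and at most $3s-1$ edges. By \eqref{graph} these cores are smaller than the
bound \eqref{core} by a factor $O(\ell^{3/2}/W)=O(W^{-2/5})$. So we may assume that the
core is a simple graph with distinct labels. For $s=0$ the root plays the role of
the core.

Given the map and the labels of the core, the other labels are generated by
independent steps of law $S$, parents before children. Each takes a prescribed
value with conditional probability at most $C/W$. A diagonal bond thus occurs with
probability $O(k/W)$. If two edges lie on the same bond, the label of their latest
vertex is forced. If they are not adjacent, two earlier vertices must also share
a label. The probability of a non-simple labelling is therefore at most
\[
C\Big(k^2/W^2+W^{-1}\textstyle\sum_u\deg(u)^2\Big).
\]
By the cycle lemma, the out-degrees of a uniform plane forest are distributed, up
to order, as a uniform weak composition of the number of edges into as many
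parts as there are vertices. Each part has second moment at most $3$. A core
vertex carries at most $6s$ trees. So the mean of $\sum\deg(u)^2$ is $O(k)$. Since
$k=o(W)$, the probability tends to zero on average. This proves
Proposition~\ref{p:mom}. \qed

\subsection{Summing the series: proof of Theorem~\ref{t:band}}

Let $\mu_W$ be $(2M\fa^{3/2})^{-1}$ times the mean counting measure of the numbers
$-(2/\fa)\log|\lambda/2|$, where $\lambda$ runs over the eigenvalues of $H$. Its Laplace
transform at $p=k\fa$ is the left side of \eqref{L}. Being convex, it converges to
$L(p)$ for all $p>0$. By the continuity theorem for Laplace transforms,
$e^{-t}\mu_W\to e^{-t}\mu$ weakly, where $\int e^{-pt}d\mu=L(p)$ for $\re p>0$. Since $H$ and
$-H$ have the same law, it remains to prove that
$d\mu=\frac{\sqrt6}\pi\varrho_\beta\,dt$.

Let $\mathsf e_\alpha=x_+^{\alpha-1}/\Gamma(\alpha)$ be the Riesz distributions, and let
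$\cF u(t)=\int e^{ixt}u(x)\,dx$. Then $\mathsf e_\alpha*\mathsf e_{\alpha'}=\mathsf e_{\alpha+\alpha'}$, and
$\cF(i^\alpha\mathsf e_\alpha)=(-t)^{-\alpha}$ on $\C^+$. Define $\cB$ on formal series, term by
term, by
\[
\cB(-t)^{-\alpha}=i^\alpha\mathsf e_\alpha .
\]
It turns products into convolutions and $\partial_t$ into multiplication by $ix$. By
Proposition~\ref{p:mom}, the series $\mathcal D=\cB\hat\Upsilon_\beta$ converges absolutely and
locally uniformly, apart from its first two terms.

The measure $\mu$ is tempered, because $L(p)=O(p^{-3/2})$ as $p\to0$. Its Fourier
transform $\int e^{-ixt}d\mu$ is the boundary value $L(0+ix)$. For $\alpha>0$, and by
differentiation for $\alpha=-\frac12$,
\[
(0+ix)^{\alpha-1}/\Gamma(\alpha)=i^{\alpha-1}\mathsf e_\alpha(x)+i^{1-\alpha}\mathsf e_\alpha(-x).
\]
The coefficients $c_s$ are real, so
\be\label{ft}
\int e^{-ixt}d\mu(t)=i\sqrt6\,\big[\mathcal D(x)-\overline{\mathcal D(-x)}\,\big].
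\ee
Thus $\mathcal D$ is supported in $[0,\infty)$ and agrees with a tempered distribution on
$(0,\infty)$. It is therefore tempered. This holds for each $\beta$. Since
$2ix\,\cB\hat v=\cB\hat y-\cB\hat\Upsilon_\beta$, the series $\cB\hat v$ also converges to a
tempered distribution.

The functions $\cF\cB\hat y$ and $\cF\cB\hat v$ are therefore holomorphic in $\C^+$. The
convolutions can be computed term by term. By Proposition~\ref{p:formal}, the two
functions solve Painlev\'e~I and the Riccati equation. They are asymptotic to
$\hat y$ and $\hat v$ in closed subsectors. This is Watson's lemma, since a tempered
distribution supported in $x\ge1$ contributes $O(|t|^Ce^{-\im t/2})$. By
Lemma~\ref{l:rigid} they equal $y$ and $v_\beta$. Hence $\cF\mathcal D=\Upsilon_\beta$, which is
continuous up to the real axis by Theorem~\ref{t:edge}. Inverting \eqref{ft} gives
\[
d\mu=\frac{i\sqrt6}{2\pi}\big(\Upsilon_\beta-\overline{\Upsilon_\beta}\big)\,dt
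=\frac{\sqrt6}\pi\,\varrho_\beta\,dt .
\]
This proves Theorem~\ref{t:band}. \qed

\section{Discussion and open problems}

The operator and the band matrices have the same edge because, in every genus,
both reduce to the integrals $f_s$. The Kontsevich integral evaluates these, and
positivity of the density of states decides how their divergent series is
summed. The following questions are not settled here.
\begin{itemize}
\item \emph{Other models.} Theorem~\ref{t:band} uses symmetry of the entries. The
wider expectation of~\cite{F}, which concerns all systems described by the
one-dimensional $\sigma$-model, remains open.
\item \emph{Finite-$N$ corrections.} We give no rate in Theorem~\ref{t:edge}. The
solution for $\beta=1$ is selected without the finite-$N$ minimal-solution
conjecture of~\cite{F}, which we do not address.
\item \emph{Localization length.} It would be interesting to know whether the
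identity $\gamma_N=T\rho/(2\nu)$ has a counterpart at the edge of band matrices.
\end{itemize}

\appendix
\section{The forbidden-side tail}\label{s:tail}

Let $t\to-\infty$, and put $\mathcal A=\int_t^04\sk=\frac45\,24^{1/4}|t|^{5/4}$. By \eqref{sigma}, the
tail \eqref{tail} is equivalent to
$-\log\int_{-\infty}^t\varrho_\beta\sim\beta\mathcal A/(2\theta)$.

The function $u=\im y$ solves $u''=12(\re y)u=(16\sk^2+O(t^{-2}))u$. It tends to zero
and is not identically zero, so it is the decaying solution. The
Liouville--Green asymptotics, inserted once into the Riccati equations for $u'/u$
and $v_4$, give
\be\label{lg}
u'/u=4\sk-\tfrac1{8t}+O(|t|^{-9/4}),\qquad v_4=\sk-\tfrac1{8t}+O(|t|^{-9/4}).
\ee
Hence $\log|u|\sim-\mathcal A$, which settles $\beta=2$.

For $\beta=1$, Eq.~\eqref{wr} gives $\im v_1=\frac34|q_1|^{-2}\int_t^\infty|u||q_1|^2$. It also
shows that $q_1$ cannot decay at both ends, so $\log|q_1|^2\sim\mathcal A/2$. The integral
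therefore has a finite positive limit, and $\log\im v_1\sim-\mathcal A/2$. This term
dominates in $\int_{-\infty}^t\varrho_1=\int_{-\infty}^t|u|+2\im v_1$.

For $\beta=4$, Eq.~\eqref{wr} gives $\im v_4=\frac34|q_4|^{-2}\int_{-\infty}^tf$ with
$f=u|q_4|^2$. By \eqref{lg}, $(f/\sk)'=f\,\big(6-\frac5{8t\sk}+O(|t|^{-5/2})\big)$. Hence
\[
\im v_4=\frac u{8\sk}\Big(1+\frac{5+o(1)}{48\,t\sk}\Big),\qquad
\varrho_4=\frac u2-4\re v_4\,\im v_4\sim\frac u{96\,t\sk}.
\]
So $\log\varrho_4\sim-\mathcal A$, which completes the proof of \eqref{tail}.

\end{document}
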